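\documentclass[a4paper,10pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{paralist}
\usepackage{hyperref}

\swapnumbers
\theoremstyle{definition}
\newtheorem{nota}[subsection]{Notation}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{setup}[subsection]{}
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\setdefaultenum{\normalfont (a)}{i.}{A.}{1.}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\kK}{\mathcal{K}}
\newcommand{\gG}{\mathcal{G}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\mean}[1]{\langle #1\rangle}

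\title{The breakdown of a KAM curve is not an isolated singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how analytic invariant curves of the standard map with a fixed Diophantine frequency disappear as the parameter varies. Computations going back to Greene and Percival indicate that the strip of analyticity of the conjugacy to the rotation closes at the critical parameter. We prove this, with a rate, for the standard map and for every map of the same form with an entire potential.

As a consequence, the critical parameter is not an isolated singularity of the curve as a function of the complex parameter. In particular, it is not an isolated branch point of finite or infinite order.
\end{abstract}

\tableofcontents

\section*{Introduction and statement of results}

By the theorem of Kolmogorov, Arnold and Moser, the standard map has for small parameters an analytic invariant curve with any given Diophantine frequency. For large parameters there is no such curve (see \cite{Mat84}). What is known about the transition between the two regimes rests mostly on numerical experiments.

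Throughout the paper, $f\neq 0$ is a $2\pi$-periodic entire function which is real on $\R$ and has mean zero. We consider
\[
 T_k(x,p)=\bigl(x+p+kf(x),\ p+kf(x)\bigr),
\]
so that $f=\sin$ gives the standard map. Fix $\omega\in\,]0,2\pi[$ such that $|e^{in\omega}-1|\geq\gamma n^{-\tau}$ for some $\gamma>0$, $\tau\geq1$ and all $n\geq 1$. A \emph{hull function} for $k\in\R$ is a real analytic map $u\colon\R\to\R$ with $u(\theta+2\pi)=u(\theta)+2\pi$ and
\begin{equation}\label{eq: hull}
 u(\theta+\omega)-2u(\theta)+u(\theta-\omega)=kf(u(\theta)).
\end{equation}
Let $\kK$ be the set of parameters which admit a hull function. It is a bounded open neighbourhood of $0$, and we call its boundary points \emph{critical parameters}. For $k\in\kK$ there is exactly one hull function $u_k$ such that $u_k-\id$ has mean zero. The invariant curve is parametrised by
\[
 W(\theta,k)=\bigl(u_k(\theta),\ u_k(\theta)-u_k(\theta-\omega)\bigr),\qquad T_k(W(\theta,k))=W(\theta+\omega,k).
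\]
The Taylor series of $W(\theta,\cdot)$ at $k=0$ is the \emph{Lindstedt series}. Finally, let $\rho(k)\in\,]0,\infty]$ be maximal such that $u_k$ extends holomorphically to the strip $|\Im\theta|<\rho(k)$.\bigskip

Greene and Percival studied this extension numerically for the golden mean (see \cite{GP81,Per82}). Their work and that of Berretti, Celletti, Chierchia and Falcolini \cite{BCCF92} predicts that $\rho(k)$ tends to zero at the critical parameter. Computations in the complex $k$-plane lead to a second prediction: the singularities of the Lindstedt series accumulate along a curve through the critical parameter (see \cite{BC90,BCCF92} and cf.\ \cite{LT94}).

Rigorous information on breakdown comes from a posteriori KAM theorems. They show that a norm of $u_k$ or a non-degeneracy constant has to blow up (see Calleja and de la Llave \cite{CL10}). This does not decide whether $u_k$ stays holomorphic on a fixed strip, and it does not determine the type of the singularity in $k$. MacKay's renormalisation picture \cite{Mac83} makes much finer predictions, and Arioli and Koch \cite{AK10} have constructed its fixed point. However, to our knowledge the standard family has not been shown to meet the stable manifold of that fixed point.\bigskip

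Our first result confirms the prediction on the width. Let $q_1<q_2<\cdots$ be the denominators of the convergents of $\omega/2\pi$, and let $d(k)$ be the distance from $k$ to $\R\setminus\kK$.\bigskip

\textbf{Theorem A} \emph{For every $\epsilon>0$ there is $n_0$ such that for all $n\geq n_0$ and $k\in\kK$
\[
 d(k)\leq e^{-\epsilon q_n}\quad\Longrightarrow\quad\rho(k)\leq \epsilon/q_n .
\]
In particular, $\rho(k)=o\bigl(|\log d(k)|^{-1/\tau}\bigr)$ as $k\in\kK$ tends to a critical parameter.}\bigskip

Read in the other direction, Theorem A is a persistence theorem. Holomorphy on a strip of given width guarantees that the curve survives on a parameter interval of definite length. No bound on the hull function is assumed.

The rate in Theorem A is strong enough to restrict the singularity in $k$. We say that a function which is analytic on an interval with endpoint $k_*$ has \emph{at most an isolated singularity} at $k_*$ if it can be continued along every path in some punctured disc around $k_*$. The continuation may have infinitely many branches, and its growth is not restricted.\bigskip

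\textbf{Theorem B} \emph{Let $k_*$ be an endpoint of a component of $\kK$. Then the angles $\theta\in\R$ for which $W(\theta,\cdot)$ has at most an isolated singularity at $k_*$ form a polar set.}\bigskip

Polar sets have Hausdorff dimension zero. For all other angles, further singularities of the analytic continuation accumulate at $k_*$. Thus the behaviour at breakdown cannot be described exactly by finitely many terms $(k_*-k)^\alpha\log^j(k_*-k)$ with holomorphic coefficients. Likewise, the ($\C^2$-valued) Lindstedt series is not algebraic and satisfies no linear differential equation with polynomial coefficients.

The computations suggest more than we prove. For the golden mean they show an approximately linear decay of $\rho$, whereas our bound is logarithmic. Moreover, Theorem B does not say on which sheets the further singularities lie.\bigskip

The proof of Theorem A has two main ingredients. By reversibility, the complexified momentum never takes a value in $2\pi\Z$, and this bounds $u_k$ on a fixed fraction of its strip. The harder point is a lower bound for $u_k'$. Here we start from the theorem of Arnaud and Berger \cite{AB16} that irrational invariant curves have zero Lyapunov exponents. We use it only for times up to $q_n$, and we control longer times by the maximum principle. Moving to a complex line which avoids the zeros of a function is a device of Sorets and Spencer \cite{SS91}. Triangularising a cocycle along a solution in order to bound its growth is familiar from the work of Avila and Jitomirskaya \cite{AJ10}. Theorem B then follows from potential theory, whose use for parameter dependence in small divisor problems goes back to Yoccoz \cite{Yoc95} and P\'erez-Marco \cite{PM01}.

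\section{Hull functions on the real line}

In this section we collect the real estimates needed later. They are uniform in $k\in\kK$.

\begin{nota}
We write $S_r=\{\theta\in\C\mid |\Im\theta|<r\}$ and denote the mean of a $2\pi$-periodic function $\varphi$ over a real period by $\mean{\varphi}$. The left hand side of \eqref{eq: hull} is abbreviated as $\Delta u$. Vectors in $\C^2$ carry the Hermitian norm and matrices the associated operator norm. All constants may depend on $f$ and $\omega$.
\end{nota}

\begin{setup}[Continued fractions]\label{setup: cf}
Two standard facts will be used. Any $q_n$ consecutive points of an orbit of $\theta\mapsto\theta+\omega$ in $\R/2\pi\Z$ meet every closed arc of length $4\pi/q_n$. Further, the Diophantine condition implies $q_{n+1}\leq Cq_n^\tau$.
\end{setup}

The next lemma is classical (cf.\ \cite{Her83,Mat84}).

\begin{lem}\label{lem: real}
\begin{enumerate}
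\item Two hull functions for the same parameter differ by a translation of $\theta$. Every hull function satisfies $u'>0$.
\item The set $\kK$ is bounded, and there is $L\geq1$ with $u_k'(\theta\pm\omega)\leq Lu_k'(\theta)$ for all $k\in\kK$ and $\theta\in\R$.
\item The set $\kK$ is open and contains $0$. For each $k_0\in\kK$ the map $(\theta,k)\mapsto u_k(\theta)$ extends holomorphically to the product of a strip $S_\sigma$ and a disc around $k_0$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $u,\tilde u$ be hull functions for $k$. Choose $t$ minimal such that $u(\cdot+t')\geq\tilde u$ for all $t'\geq t$. The periodic function $w=u(\cdot+t)-\tilde u$ is non-negative and has a zero. At any zero $\theta_0$, equation \eqref{eq: hull} gives $\Delta w(\theta_0)=0$, whence $w(\theta_0\pm\omega)=0$. As $\omega/2\pi$ is irrational, $w$ vanishes identically.

For $\tilde u=u$ this forces $t=0$, so $u'\geq0$. Differentiating \eqref{eq: hull} yields
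\begin{equation}\label{eq: jacobi}
 u'(\theta+\omega)+u'(\theta-\omega)=\bigl(2+kf'(u(\theta))\bigr)u'(\theta).
\end{equation}
Hence the zero set of $u'$ is invariant under translation by $\omega$. Since $\mean{u'}=1$, it is empty.

(b) By \eqref{eq: jacobi} we have $2+kf'>0$ on $\R$. As $f'$ takes both signs, $\kK$ is bounded. Any upper bound $L\geq1$ for $2+kf'(x)$ on $\kK\times\R$ has the required property.

(c) The identity is a hull function for $k=0$. Each $u_{k_0}$ satisfies the assumptions of Proposition \ref{prop: KAM} for large $M$. That proposition, whose proof uses only (a) and (b), provides a holomorphic family $u(\theta,k)$ of solutions through $u_{k_0}$. By (a), we have $u_k(\theta)=u(\theta-m(k),k)$ for real $k$ near $k_0$, where $m(k)=\mean{u(\cdot,k)-\id}$.
\end{proof}

\begin{setup}[A compact family of circle maps]\label{setup: G}
Let $\gG$ be the set of pairs $(k,g)$ such that $k\in\overline{\kK}$ and $g$ is an increasing homeomorphism of $\R$ with the following properties: both $g$ and $g^{-1}$ are $L$-Lipschitz, $g-\id$ is $2\pi$-periodic, $g^n(0)/n\to\omega$, and
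\[
 g+g^{-1}=2\,\id+kf .
\]
As $\omega\in\,]0,2\pi[$, we have $0<g-\id<2\pi$. By the Arzel\`a--Ascoli theorem and the continuity of the rotation number, $\gG$ is compact for uniform convergence. Hence there is a compact interval $J\subseteq\,]0,2\pi[$ which contains the values of $g-\id$ for all $(k,g)\in\gG$.

For $k\in\kK$ define $g_k$ by $g_k(u_k(\theta))=u_k(\theta+\omega)$. Lemma \ref{lem: real} shows that $(k,g_k)\in\gG$.
\end{setup}

\begin{setup}[Transfer matrices]
For $k,x\in\C$ put
\[
 B_k(x)=\begin{pmatrix}2+kf'(x)&-1\\1&0\end{pmatrix}.
\]
This is the derivative of $T_k$ in the coordinates $(x,x-p)$. For $k\in\kK$ and $\theta\in S_{\rho(k)}$ we set
\[
 A_k^m(\theta)=B_k\bigl(u_k(\theta+(m-1)\omega)\bigr)\cdots B_k\bigl(u_k(\theta)\bigr),\qquad
 \xi_k(\theta)=\begin{pmatrix}u_k'(\theta)\\u_k'(\theta-\omega)\end{pmatrix}.
\]
These maps are holomorphic, $2\pi$-periodic and real on $\R$. Since $f$ is entire, \eqref{eq: hull} and \eqref{eq: jacobi} hold on all of $S_{\rho(k)}$. Therefore
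\begin{equation}\label{eq: transfer}
 A_k^m(\theta)\xi_k(\theta)=\xi_k(\theta+m\omega).
\end{equation}
\end{setup}

\begin{lem}\label{lem: subexp}
For every $\beta>0$ there is $N\geq1$ with $\norm{A_k^N(\theta)}\leq e^{\beta N}$ for all $k\in\kK$ and $\theta\in\R$.
\end{lem}

\begin{proof}
Consider the continuous functions
\[
 \varphi_m\colon\gG\to[0,\infty[,\qquad\varphi_m(k,g)=\max_{x\in\R}\log\norm{B_k(g^{m-1}(x))\cdots B_k(x)} .
\]
Fix $(k,g)\in\gG$. The graph of $\id-g^{-1}$ is an essential curve in $(\R/2\pi\Z)\times\R$ which is invariant under the symplectic twist map $T_k$. The dynamics on it is given by $g$, so it has irrational rotation number and is uniquely ergodic. By \cite[Corollary 1]{AB16}, the invariant measure on such a curve of a $C^{1+\alpha}$ symplectic twist map has zero Lyapunov exponents. For a continuous cocycle over a uniquely ergodic system, the top exponent bounds the exponential growth rate uniformly in the base point (see \cite[Corollary 2]{Fur97}). Thus $\varphi_m(k,g)/m\to0$.

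Now $\varphi_{2m}\leq2\varphi_m$, so the functions $2^{-j}\varphi_{2^j}$ decrease to zero on the compact set $\gG$. By Dini's theorem they converge uniformly. Evaluating at $(k,g_k)$ proves the assertion.
\end{proof}

\section{The momentum omits the multiples of \texorpdfstring{$2\pi$}{2 pi}}

In this section we show that holomorphy of $u_k$ on a strip implies bounds on a smaller strip. Fix $\kappa>0$ with $[-2\kappa,2\kappa]\subseteq\kK$ and put $\kK'=\{k\in\kK\mid|k|\geq\kappa\}$. This set contains every $k\in\kK$ with $d(k)\leq\kappa$.

\begin{lem}\label{lem: omit}
For $k\in\kK$ the function $p_k(\theta)=u_k(\theta)-u_k(\theta-\omega)$ takes no value in $2\pi\Z$ on $S_{\rho(k)}$.
\end{lem}

\begin{proof}
Assume that $p_k(\theta_0)=2\pi l$ with $l\in\Z$. The sequence $x_j=u_k(\theta_0+j\omega)-2\pi lj$ satisfies
\[
 x_{j+1}-2x_j+x_{j-1}=kf(x_j),\qquad x_0=x_{-1}.
\]
The sequence $(x_{-1-j})_{j\in\Z}$ solves the same recursion and has the same values at $j=0$ and $j=-1$. Hence $x_j=x_{-1-j}$ for all $j$.

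On the other hand, $u_k-\id$ is bounded on the horizontal line through $\theta_0$, so $x_j=(\omega-2\pi l)j+O(1)$ as $j\to\pm\infty$. We obtain $\omega=2\pi l$, a contradiction.
\end{proof}

\begin{prop}\label{prop: close}
For every $\delta>0$ there is $\eta\in\,]0,1[$ such that
\[
 |u_k(z)-u_k(x)|\leq\delta
\]
whenever $k\in\kK'$, $x\in\R$ and $|z-x|\leq\eta r$ for a real number $r\in\,]0,\rho(k)]$.
\end{prop}

\begin{proof}
We claim that there is $\mu>0$ with the following property. If $Z\subseteq\C$ is connected, contains a real point $t$ and satisfies $|f-f(t)|\leq\mu$ on $Z$, then $Z$ lies in the closed disc of radius $\delta$ around $t$.

Otherwise there are counterexamples $(Z_j,t_j)$ with $\mu_j\to0$. By periodicity we may assume $t_j\to t$. As $f$ is not constant, there is a circle around $t$ of radius less than $\delta/2$ on which $f-f(t)$ has no zero. For large $j$ the set $Z_j$ meets this circle, although $\sup_{Z_j}|f-f(t)|\to0$. This proves the claim.

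By Lemma \ref{lem: omit}, $p_k$ maps the disc of radius $r$ around $x$ into the hyperbolic domain $\C\setminus2\pi\Z$. Moreover, $p_k(x)$ lies in the compact interval $J$ from \ref{setup: G}. The Schwarz--Pick lemma thus provides $\eta$, depending only on $J$ and $\kappa\mu$, such that $|p_k(z)-p_k(x)|\leq\kappa\mu/2$ for $|z-x|\leq\eta r$. Apply this at $x$ and at $x+\omega$. Since
\[
 kf(u_k(z))=p_k(z+\omega)-p_k(z),
\]
we get $|f(u_k(z))-f(u_k(x))|\leq\mu$ on the disc $|z-x|\leq\eta r$. It remains to apply the claim to the image of this disc under $u_k$.
\end{proof}

\begin{lem}\label{lem: strip}
For every $\beta>0$ there are $\eta\in\,]0,1[$ and $C>0$ such that
\[
 \norm{A_k^m(\theta)}\leq Ce^{\beta m}\quad(m\geq0)\qquad\text{and}\qquad|u_k'(\theta)|\leq C/r
\]
for all $k\in\kK'$, all real $r\in\,]0,\rho(k)]$ and all $\theta\in S_{\eta r}$.
\end{lem}

\begin{proof}
Take $N$ from Lemma \ref{lem: subexp} for $\beta/2$. The product $B_k(x_N)\cdots B_k(x_1)$ is uniformly continuous on the set where $k\in\overline{\kK}$ and all $|\Im x_j|\leq1$. Hence there is $\delta\in\,]0,1]$ such that moving real points $x_j$ by at most $\delta$ changes the product by at most $e^{\beta N}-e^{\beta N/2}$.

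Let $2\eta$ be the constant of Proposition \ref{prop: close} for this $\delta$. Comparing $\theta$ with $\Re\theta$, we obtain $\norm{A_k^N(\theta)}\leq e^{\beta N}$ and $|\Im u_k(\theta)|\leq1$ on $S_{2\eta r}$. Splitting $A^m_k$ into blocks of length $N$ gives the first estimate. Cauchy's inequality on the disc of radius $\eta r$ around $\theta\in S_{\eta r}$ gives $|u_k'(\theta)|\leq\delta/(\eta r)$.
\end{proof}

\section{The strip of analyticity closes at breakdown}

In this section we prove Theorem A. To apply KAM theory we need a lower bound for $u_k'$. We prepare it with a standard minimum modulus estimate.

\begin{lem}\label{lem: minmod}
For every $h>0$ there is $C>0$ with the following property. Let $\varphi$ be holomorphic on $S_h$ with $|\varphi(0)|\geq1$ and $|\varphi|\leq e^\Lambda$, where $\Lambda\geq1$. Then there is $y\in[h/4,h/2]$ such that
\[
 |\varphi(x+iy)|\geq e^{-C\Lambda^2}\qquad\text{for all }x\in[-2\pi,2\pi].
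\]
\end{lem}

\begin{proof}
Let $\psi$ map $S_h$ conformally onto the unit disc with $\psi(0)=0$. Choose $r_0<r_1<1$ such that $|\psi|\leq r_0$ on the rectangle $|\Re\zeta|\leq2\pi$, $|\Im\zeta|\leq h/2$. In this proof $C$ denotes constants which depend only on $h$.

By Jensen's formula, $\varphi\circ\psi^{-1}$ has $m\leq C\Lambda$ zeros $w_1,\dots,w_m$ in the disc $|w|<r_1$, counted with multiplicity. Write
\[
 \varphi(\psi^{-1}(w))=\chi(w)\prod_{j=1}^m\frac{r_1(w-w_j)}{r_1^2-\overline{w_j}w}.
\]
On this disc $\chi$ has no zero and $|\chi|\leq e^\Lambda$, and $|\chi(0)|\geq1$. Harnack's inequality for $\Lambda-\log|\chi|$ gives $|\chi(w)|\geq e^{-C\Lambda}$ for $|w|\leq r_0$.

Pick $y\in[h/4,h/2]$ at distance at least $h/(8(m+1))$ from all the numbers $\Im\psi^{-1}(w_j)$. The map $\psi^{-1}$ is Lipschitz on $|w|\leq r_1$. Hence for $w=\psi(x+iy)$ with $|x|\leq2\pi$, each factor of the product has modulus at least $|w-w_j|/2\geq1/(C(m+1))$. As $m\leq C\Lambda$, the assertion follows.
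\end{proof}

\begin{prop}\label{prop: lower}
Let $c,\beta>0$. There is $n_0$ such that for all $n\geq n_0$ and all $k\in\kK'$ with $\rho(k)\geq c/q_n$ we have
\[
 u_k'(\theta)\geq e^{-10\beta q_n}\qquad\text{for all }\theta\in\R.
\]
\end{prop}

\begin{proof}
Write $q=q_n$ and drop the index $k$. Constants may depend on $c$ and $\beta$, but not on $k$ or $n$. All estimates are meant for sufficiently large $n$.

Apply Lemma \ref{lem: strip} with $r=c/q$ and put $h=\eta c/2$. Together with Cauchy's inequality this gives
\begin{equation}\label{eq: upper}
 \norm{A^m}\leq Ce^{\beta m},\qquad|u'|\leq q^2,\qquad|u''|\leq q^3\qquad\text{on }S_{h/q}.
\end{equation}
Since $\mean{u'}=1$, there is $\theta_*\in\R$ with $u'(\theta_*)\geq1$.\medskip

\textbf{Step 1: A horizontal line on which $\xi$ is not small.}
Lemma \ref{lem: minmod} applies to $\varphi(\zeta)=u'(\theta_*+\zeta/q)$ with $\Lambda=2\log q$. It yields a line $\ell=\{\Im\theta=y/q\}\subseteq S_{h/q}$ with $y>0$ and a closed segment $I\subseteq\ell$ of length $4\pi/q$ on which $|u'|\geq e^{-C(\log q)^2}$.

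Let $\theta\in\ell$. By \ref{setup: cf} there is $0\leq j<q$ with $\theta+j\omega\in I+2\pi\Z$. From \eqref{eq: transfer} and \eqref{eq: upper} we deduce $e^{-C(\log q)^2}\leq Ce^{\beta q}|\xi(\theta)|$. With $Q=e^{2\beta q}$ we thus have
\[
 Q^{-1}\leq|\xi(\theta)|\leq Q\qquad\text{for all }\theta\in\ell.
\]

\textbf{Step 2: Linear growth of the transfer matrices.}
On $\ell$ write $\xi=(\xi_1,\xi_2)$ and define
\[
 P=\begin{pmatrix}\xi_1&-\overline{\xi_2}/|\xi|^2\\ \xi_2&\overline{\xi_1}/|\xi|^2\end{pmatrix}.
\]
The columns of $P$ are orthogonal and $\det P=1$, whence $\norm{P}=\norm{P^{-1}}\leq Q$. By \eqref{eq: transfer} and $\det A^1=1$,
\[
 P(\theta+\omega)^{-1}A^1(\theta)P(\theta)=\begin{pmatrix}1&t(\theta)\\0&1\end{pmatrix}\qquad\text{with }|t(\theta)|\leq CQ^2.
\]
Multiplying these identities along an orbit, we obtain
\begin{equation}\label{eq: linear}
 \norm{A^m(\theta)}\leq CmQ^4\qquad\text{for all }m\geq1
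\end{equation}
and all $\theta\in\ell$. As $A^m$ is real on $\R$, the same bound holds on the complex conjugate line. The map $A^m$ is holomorphic and periodic on a neighbourhood of the closed strip between the two lines. By the maximum principle, \eqref{eq: linear} holds for all $\theta\in\R$.\medskip

\textbf{Step 3: Return to the real line.}
By \eqref{eq: upper} we have $u'\geq1/2$ on the closed interval $I_*$ of length $q^{-3}$ centred at $\theta_*$. Let $q_l$ be the first denominator with $q_l\geq4\pi q^3$. Then $q_l\leq Cq^{3\tau}$ by \ref{setup: cf}, and for each $\theta\in\R$ there is $1\leq m\leq q_l$ with $\theta+m\omega\in I_*+2\pi\Z$. Now \eqref{eq: transfer}, \eqref{eq: linear} and Lemma \ref{lem: real} (b) give
\[
 \tfrac12\leq|\xi(\theta+m\omega)|\leq Cq^{3\tau}e^{8\beta q}(1+L)\,u'(\theta).
\]
For large $n$ this implies $u'(\theta)\geq e^{-10\beta q}$.
\end{proof}

We are now in a position to prove Theorem A.

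\begin{thm}\label{thm: A}
For every $\epsilon>0$ there is $n_0$ such that $\rho(k)\leq\epsilon/q_n$ holds for all $n\geq n_0$ and all $k\in\kK$ with $d(k)\leq e^{-\epsilon q_n}$. Moreover, $\rho(k)\,|\log d(k)|^{1/\tau}\to0$ as $d(k)\to0$.
\end{thm}

\begin{proof}
Let $b$ be the exponent from Proposition \ref{prop: KAM} and put $\beta=\epsilon/(12b)$. Assume that $d(k)\leq e^{-\epsilon q}$ and $\rho(k)>\epsilon/q$ for some $q=q_n$. We derive a contradiction if $n$ exceeds a bound which does not depend on $k$.

For large $n$ we have $k\in\kK'$. Thus Proposition \ref{prop: lower} and the bounds \eqref{eq: upper} apply with $c=\epsilon$. Put $M=e^{11\beta q}$. For large $n$ and $\theta\in S_{1/M}\subseteq S_{h/q}$ we obtain
\[
 |\Im u_k(\theta)|\leq q^2/M\leq1,\qquad M^{-1}\leq e^{-10\beta q}-q^3/M\leq|u_k'(\theta)|\leq q^2\leq M.
\]
By Proposition \ref{prop: KAM}, $d(k)\geq M^{-b}=e^{-11\epsilon q/12}$. This is the desired contradiction.

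For the last assertion let $\epsilon\leq1$, and choose $n$ maximal with $q_n\leq|\log d(k)|$. If $d(k)$ is small, then $n\geq n_0$ and hence $\rho(k)\leq\epsilon/q_n$. Since $|\log d(k)|<q_{n+1}\leq Cq_n^\tau$, we get $\rho(k)\,|\log d(k)|^{1/\tau}\leq C^{1/\tau}\epsilon$.
\end{proof}

\section{Critical parameters are not isolated singularities}

In this section we prove Theorem B. An isolated singularity would force the strip to close more slowly than Theorem A permits. To see this we use the cross theorem of Siciak and Zahariuta, which we recall first (see \cite[Section 3.2 and Theorem 5.4.1]{JP11}).

\begin{setup}[The cross theorem]\label{setup: cross}
Let $D\subsetneq\C$ be a simply connected domain and $E\subseteq D$. Take the supremum of all subharmonic functions on $D$ which are $\leq1$ on $D$ and $\leq0$ on $E$, and denote its upper semicontinuous regularisation by $h_{E,D}$. A non-empty set $E$ is \emph{locally regular} if $h_{E\cap U,U}(a)=0$ for every $a\in E$ and every disc $U$ around $a$. In this case $h_{E,D}=0$ on $E$. Open sets and the real line are locally regular, and every non-polar set contains a locally regular subset.

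Let $E\subseteq D$ and $V\subseteq H$ be locally regular subsets of two such domains. Let $\Phi$ be a function on $(E\times H)\cup(D\times V)$ such that $\Phi(\theta,\cdot)$ is holomorphic on $H$ for all $\theta\in E$ and $\Phi(\cdot,s)$ is holomorphic on $D$ for all $s\in V$. Then $\Phi$ extends to a holomorphic function on the open set
\[
 \{(\theta,s)\in D\times H\mid h_{E,D}(\theta)+h_{V,H}(s)<1\}.
\]
\end{setup}

\begin{setup}[The logarithmic coordinate]\label{setup: log}
Let $k_*$ be an endpoint of a component of $\kK$. Put $k(s)=k_*\pm e^{-s}$, with the sign chosen such that $k(s)$ lies in this component for all real $s$ larger than some $m_0\in\N$. By Lemma \ref{lem: real} (c), the map
\[
 \Phi(\theta,s)=W(\theta,k(s))
\]
is real analytic on $\R\times\,]m_0,\infty[$. The half-planes $H_m=\{\Re s>m\}$ are the universal coverings of punctured discs around $k_*$. By the monodromy theorem, $W(\theta,\cdot)$ has at most an isolated singularity at $k_*$ if and only if $\theta$ belongs to one of the sets
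\[
 E_m=\{\theta\in\R\mid\Phi(\theta,\cdot)\text{ extends holomorphically to }H_m\},\qquad m\in\N,\ m\geq m_0.
\]
\end{setup}

A countable union of polar sets is polar. Hence Theorem B follows from the next result.

\begin{thm}
Each of the sets $E_m$ is polar.
\end{thm}

\begin{proof}
Assume that $E_m$ is not polar, and write $H=H_m$. Let
\[
 G(s)=\log\left|\frac{s-m+1}{s-m-1}\right|
\]
be the Green function of $H$ with pole $m+1$. For large $\lambda$ the set $V=\{G>\lambda\}$ is a small disc which contains $m+1$. By Lemma \ref{lem: real} (c) we can fix $\lambda$ and $\sigma>0$ such that $\Phi$ is holomorphic on $S_\sigma\times V$. The Phragm\'en--Lindel\"of principle gives
\begin{equation}\label{eq: extremal}
 h_{V,H}(s)\leq\max\{0,\,1-G(s)/\lambda\}<1,\qquad h_{\R,S_\sigma}(\theta)\leq|\Im\theta|/\sigma .
\end{equation}

\textbf{Step 1: Every real angle belongs to $E_m$.}
Choose a locally regular subset $E\subseteq E_m$ and a point $\theta_1\in E$. Apply \ref{setup: cross} with $D=S_\sigma$ to both components of $\Phi$. By \eqref{eq: extremal} we obtain a holomorphic extension $\hat\Phi$ to an open set which contains $\{\theta_1\}\times H$.

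Let $H'\supseteq V$ be a relatively compact disc in $H$. There is an open interval $U$ around $\theta_1$ such that $\hat\Phi$ is defined on $U\times H'$. Every $\theta\in\R$ can be written as $\theta=\theta'+j\omega+2\pi l$ with $\theta'\in U$, $j\geq0$ and $l\in\Z$. As $T_k(x,p)$ is entire in $(k,x,p)$, the map
\[
 s\mapsto T_{k(s)}^j\bigl(\hat\Phi(\theta',s)\bigr)+(2\pi l,0)
\]
is holomorphic on $H'$. It agrees with $\Phi(\theta,\cdot)$ on $V\cap\R$, and thus on $H'\cap\R$ by the identity theorem. The discs $H'$ exhaust $H$, so $\theta\in E_m$.\medskip

\textbf{Step 2: A lower bound for the width.}
By Step 1 we may apply \ref{setup: cross} again, now with $E=\R$. For real $s>m$ outside $V$, the estimates \eqref{eq: extremal} show that $\Phi(\cdot,s)$ extends holomorphically to the strip $|\Im\theta|<\sigma G(s)/\lambda$. Since $sG(s)\to2$ as $s\to\infty$, we conclude that
\[
 \rho(k(s))\geq\frac{\sigma}{\lambda s}\qquad\text{for all large real }s.
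\]
Now take $s=q_n$. Then $d(k(s))\leq e^{-q_n}$, and for large $n$ the last inequality contradicts Theorem \ref{thm: A} with any $\epsilon<\min\{1,\sigma/\lambda\}$.
\end{proof}

\begin{rem}
The mere convergence $\rho(k)\to0$ would not suffice for this argument. The series $\sum_{n\in\Z}e^{-|n|/s}e^{in\theta}$ is holomorphic near $\R\times\{\Re s>0\}$, and for real $s$ its maximal strip of holomorphy in $\theta$ is $S_{1/s}$. Thus a decay of exact order $1/|\log d(k)|$ is compatible with an isolated branch point of infinite order. Theorem A rules out this order along the sequence $s=q_n$.
\end{rem}

\appendix
\section{A persistence theorem with polynomial constants}

In this appendix we prove the version of the invariant curve theorem used above. The method is the Lagrangian Newton scheme of Salamon and Zehnder \cite{SZ89} and Levi and Moser \cite{LM01}. We include the argument because we need complex parameters and the dependence of the constants on the given curve.

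\begin{prop}\label{prop: KAM}
There is $b\geq1$, depending only on $f$ and $\omega$, with the following property. Let $k_0\in\kK$ and $M\geq2$. Assume that $u_0=u_{k_0}$ is holomorphic on $S_{1/M}$ and satisfies there
\[
 |\Im u_0|\leq1,\qquad M^{-1}\leq|u_0'|\leq M.
\]
Then there is a holomorphic function $u$ on $S_{1/(2M)}\times\{k\in\C\mid|k-k_0|<M^{-b}\}$ which is real for real arguments and satisfies $u(\cdot,k_0)=u_0$, such that each $u(\cdot,k)$ solves \eqref{eq: hull} and $u(\cdot,k)-\id$ is $2\pi$-periodic.
\end{prop}

\begin{proof}
Let $\norm{\cdot}_s$ be the supremum norm on $S_s$. Put $\nabla^+z=z(\cdot+\omega)-z$ and $\nabla^-z=z-z(\cdot-\omega)$. Let $\varphi$ be periodic, bounded and holomorphic on $S_s$ with $\mean{\varphi}=0$. Fourier expansion shows that each of the equations $\nabla^\pm z=\varphi$ has a unique periodic solution of mean zero, and that
\begin{equation}\label{eq: small}
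 \norm{z}_{s-\delta}\leq C\delta^{-\tau-1}\norm{\varphi}_s\qquad(0<\delta<s\leq1).
\end{equation}
Let $|k-k_0|\leq1$, so that $|k|$ is bounded by Lemma \ref{lem: real} (b).\medskip

\textbf{Step 1: The Newton step.}
Let $s\leq1/M$. Call a holomorphic function $u$ on $S_s$ \emph{admissible} if $v=u-\id$ is periodic and
\[
 \norm{u-u_0}_s+\norm{u'-u_0'}_s\leq M^{-9}.
\]
Then $|\Im u|\leq2$ and $(2M)^{-1}\leq|u'|\leq2M$. Put $a=u'\cdot u'(\cdot+\omega)$, and define $a_0$ in the same way from $u_0$. We have $\norm{1/a-1/a_0}_s\leq6M^{-6}$. Since $u_0'>0$ on $\R$, we also have $\mean{1/a_0}\geq M^{-2}$. Therefore $|\mean{1/a}|\geq M^{-2}/2$.

Let $R=R(u)=\Delta u-kf(u)$. Then $\mean{u'f(u)}=0$ because $f$ has a periodic primitive. Integration by parts gives $\mean{u'\Delta u}=\mean{\Delta v}+\mean{v'\Delta v}=0$. Hence $\mean{u'R}=0$, and we can define periodic functions $g,z$ of mean zero and a correction $w$ by
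\[
 \nabla^-g=-u'R,\qquad\nabla^+z=\frac1a\left(g-\frac{\mean{g/a}}{\mean{1/a}}\right),\qquad w=u'z.
\]
By construction $\nabla^-(a\nabla^+z)=-u'R$. Expanding the differences and using $R'=\Delta u'-kf'(u)u'$, we find
\[
 \nabla^-(a\nabla^+z)=u'\Delta w-w\Delta u'=u'\bigl(\Delta w-kf'(u)w\bigr)-wR'.
\]
Thus $\Delta w-kf'(u)w=-R+zR'$, and consequently
\[
 R(u+w)=zR'-k\bigl(f(u+w)-f(u)-f'(u)w\bigr).
\]
Now use \eqref{eq: small}, Cauchy's inequality and the boundedness of $f''$ on $|\Im x|\leq3$. Since $M/\delta\geq4$ for $0<\delta<s$, all constants can be absorbed into powers of $M/\delta$. We obtain $\nu\geq1$, depending only on $f$ and $\omega$, such that
\begin{equation}\label{eq: newton}
 \norm{w}_{s-\delta}+\norm{w'}_{s-\delta}\leq(M/\delta)^\nu\norm{R}_s,\qquad
 \norm{R(u+w)}_{s-\delta}\leq(M/\delta)^\nu\norm{R}_s^2
\end{equation}
whenever $(M/\delta)^\nu\norm{R}_s\leq1$.\medskip

\textbf{Step 2: The iteration.}
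Put $s_0=1/M$, $\delta_j=2^{-j-2}/M$ and $s_{j+1}=s_j-\delta_j$. Then $s_j>1/(2M)$ and $M/\delta_j\leq M^{j+4}$. Starting from $u^{(0)}=u_0$, let $u^{(j+1)}=u^{(j)}+w_j$ be given by Step 1. We claim that $u^{(j)}$ is admissible on $S_{s_j}$ and that
\[
 \norm{R(u^{(j)})}_{s_j}\leq M^{-2\nu(j+10)}.
\]
Since $R(u_0)=(k_0-k)f(u_0)$, this holds for $j=0$ if $|k-k_0|<M^{-b}$ and $b$ is large in terms of $\nu$ and $f$. Suppose that it holds up to the index $j$. By \eqref{eq: newton},
\[
 \norm{w_i}_{s_{i+1}}+\norm{w_i'}_{s_{i+1}}\leq M^{-\nu(i+16)}\qquad(0\leq i\leq j).
\]
The sum of these bounds is less than $M^{-9}$, so $u^{(j+1)}$ is admissible. Its error is at most $M^{-\nu(3j+36)}\leq M^{-2\nu(j+11)}$, which proves the claim.

Each $u^{(j)}$ is holomorphic in $(\theta,k)$, is real for real arguments, and equals $u_0$ at $k=k_0$. The sequence converges uniformly on $S_{1/(2M)}\times\{|k-k_0|<M^{-b}\}$, and its limit has the required properties.
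\end{proof}

\phantomsection
\addcontentsline{toc}{section}{References}
\begin{thebibliography}{BCCF92}

\bibitem[AK10]{AK10} G. Arioli and H. Koch, \emph{The critical renormalization fixed point for commuting pairs of area-preserving maps}, Comm. Math. Phys. 295 (2010), 415--429.

\bibitem[AB16]{AB16} M.-C. Arnaud and P. Berger, \emph{The non-hyperbolicity of irrational invariant curves for twist maps and all that follows}, Rev. Mat. Iberoam. 32 (2016), 1295--1310. Numbering as in arXiv:1411.7072.

\bibitem[AJ10]{AJ10} A. Avila and S. Jitomirskaya, \emph{Almost localization and almost reducibility}, J. Eur. Math. Soc. 12 (2010), 93--131.

\bibitem[BCCF92]{BCCF92} A. Berretti, A. Celletti, L. Chierchia and C. Falcolini, \emph{Natural boundaries for area-preserving twist maps}, J. Stat. Phys. 66 (1992), 1613--1630.

\bibitem[BC90]{BC90} A. Berretti and L. Chierchia, \emph{On the complex analytic structure of the golden invariant curve for the standard map}, Nonlinearity 3 (1990), 39--44.

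\bibitem[CL10]{CL10} R. Calleja and R. de la Llave, \emph{A numerically accessible criterion for the breakdown of quasi-periodic solutions and its rigorous justification}, Nonlinearity 23 (2010), 2029--2058.

\bibitem[Fur97]{Fur97} A. Furman, \emph{On the multiplicative ergodic theorem for uniquely ergodic systems}, Ann. Inst. H. Poincar\'e Probab. Statist. 33 (1997), 797--815.

\bibitem[GP81]{GP81} J. M. Greene and I. C. Percival, \emph{Hamiltonian maps in the complex plane}, Physica D 3 (1981), 530--548.

\bibitem[Her83]{Her83} M. R. Herman, \emph{Sur les courbes invariantes par les diff\'eomorphismes de l'anneau, Vol.\ 1}, Ast\'erisque 103--104 (1983).

\bibitem[JP11]{JP11} M. Jarnicki and P. Pflug, \emph{Separately Analytic Functions}, EMS Tracts in Mathematics 16, European Mathematical Society, 2011.

\bibitem[LM01]{LM01} M. Levi and J. Moser, \emph{A Lagrangian proof of the invariant curve theorem for twist mappings}, Proc. Sympos. Pure Math. 69 (2001), 733--746.

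\bibitem[LT94]{LT94} R. de la Llave and S. Tompaidis, \emph{Nature of singularities for analyticity domains of invariant curves}, Phys. Rev. Lett. 73 (1994), 1459--1463.

\bibitem[Mac83]{Mac83} R. S. MacKay, \emph{A renormalisation approach to invariant circles in area-preserving maps}, Physica D 7 (1983), 283--300.

\bibitem[Mat84]{Mat84} J. N. Mather, \emph{Non-existence of invariant circles}, Ergodic Theory Dynam. Systems 4 (1984), 301--309.

\bibitem[Per82]{Per82} I. C. Percival, \emph{Chaotic boundary of a Hamiltonian map}, Physica D 6 (1982), 67--77.

\bibitem[PM01]{PM01} R. P\'erez-Marco, \emph{Total convergence or general divergence in small divisors}, Comm. Math. Phys. 223 (2001), 451--464.

\bibitem[SZ89]{SZ89} D. Salamon and E. Zehnder, \emph{KAM theory in configuration space}, Comment. Math. Helv. 64 (1989), 84--132.

\bibitem[SS91]{SS91} E. Sorets and T. Spencer, \emph{Positive Lyapunov exponents for Schr\"odinger operators with quasi-periodic potentials}, Comm. Math. Phys. 142 (1991), 543--566.

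\bibitem[Yoc95]{Yoc95} J.-C. Yoccoz, \emph{Th\'eor\`eme de Siegel, nombres de Bruno et polyn\^omes quadratiques}, Ast\'erisque 231 (1995), 3--88.

\end{thebibliography}
\end{document}
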